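\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]

\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\di}{diam}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Uniformization of N\"obeling metric spaces]
{Quasi-symmetric uniformization of N\"obeling metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The David-Semmes theorem recognizes the conformal gauge of the Cantor set by three quasi-symmetric invariant properties.
We prove a uniformization theorem of the same form in every dimension.
We call a complete, separable, bounded metric space $n$-standard if it has Nagata dimension at most $n$, is uniformly $(n-1)$-connected, and is uniformly $n$-branching.
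The last property is an extreme failure of the doubling property.
We show that for every $n$ the $n$-standard spaces form exactly one conformal gauge, which is carried by the $n$-dimensional N\"obeling space.
Every bounded separable metric space of Nagata dimension at most $n$ embeds quasi-symmetrically into each of them.
\end{abstract}
\maketitle

\section{Introduction}
A homeomorphism $h:X\to Y$ of metric spaces is called \emph{quasi-symmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
d(x,y)\le t\,d(x,z)\quad\Longrightarrow\quad d(hx,hy)\le \eta(t)\,d(hx,hz).
\]
The spaces quasi-symmetrically equivalent to $X$ form its \emph{conformal gauge} (see \cite{H}).
The uniformization problem asks for intrinsic properties that determine a gauge.

David and Semmes \cite[Proposition 15.11]{DS} solved this problem for the Cantor set: the compact spaces that are doubling, uniformly disconnected and uniformly perfect form a single gauge.
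Ishiki \cite{I} proved that each of the seven ways in which these properties can fail gives continuum many gauges of Cantor spaces.
Uniformization theorems are also known for the circle \cite{TV}, the $2$-sphere \cite{BK} and a self-similar tree \cite{BM}, among other spaces of dimension at most two.
The natural extensions to higher dimensions are false.
For spheres this was shown by Semmes \cite{S}.
The higher-dimensional analogues of the Cantor set are the Menger compacta, and already the Menger curve carries infinitely many gauges of boundaries of hyperbolic groups \cite{Bou}.

In this paper we show that uniqueness returns, in all dimensions, when the doubling property is replaced by its extreme opposite.
We first introduce our three properties.
Let $X$ be a bounded metric space with at least two points.
Recall that $X$ has \emph{Nagata dimension at most $n$} if there is a constant $c_0$ such that for every $r>0$ some cover of $X$ has multiplicity at most $n+1$, mesh at most $c_0r$, and Lebesgue number at least $r$.

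Consider pairs $(u,r)$, where $0<r\le\di X$ and $u$ maps the closed unit ball $D^k$, or its boundary $S^{k-1}$, into $X$.
We call a family of such pairs \emph{normal} if the maps $u$, regarded as maps into $(X,d/r)$, are equicontinuous.
We write $\di u$ for the diameter of the image.

\begin{df}\label{def:uc}
We call $X$ \emph{uniformly $(n-1)$-connected} if there is a constant $c$ with the following property.
For $1\le k\le n$, every normal family of pairs $(u,r)$ with $u:S^{k-1}\to X$ and $\di u\le r$ admits a normal family of extensions $(\bar u,r)$ to $D^k$ with $\di \bar u\le cr$.
\end{df}

\begin{df}
We call $X$ \emph{uniformly $n$-branching} if for every $\ep>0$ there is $\delta>0$ with the following property.
For every normal family of pairs $(u,r)$ with $u:D^n\to X$ and $\di u\le r$, each $u$ has approximations $u_1,u_2,\dots$ such that
\[
d(u_i,u)\le\ep r,\qquad d\bigl(u_i(D^n),u_j(D^n)\bigr)\ge\delta r\quad(i\ne j),
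\]
and all the pairs $(u_i,r)$ together form a normal family.
\end{df}

\begin{df}
We call $X$ \emph{$n$-standard} if it is complete and separable, has Nagata dimension at most $n$, is uniformly $(n-1)$-connected, and is uniformly $n$-branching.
\end{df}

For $n=0$, the condition on the dimension is uniform disconnectedness and the connectivity condition is void.
The branching condition then says that every ball of radius $r\le\di X$ contains an infinite $\delta r$-separated set.

The \emph{N\"obeling space} $\nu^n$ is the set of points of $\rr^{2n+1}$ with at most $n$ rational coordinates.
Our main result is the following:

\begin{thm}\label{thm:main}
For every $n\ge0$ there is a metric space $\NN^n$, homeomorphic to $\nu^n$, such that a metric space is quasi-symmetrically equivalent to $\NN^n$ if and only if it is $n$-standard.
\end{thm}

The David-Semmes theorem is the quasi-symmetric form of Brouwer's characterization of the Cantor set.
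In the same way, Theorem \ref{thm:main} is the quasi-symmetric form of the characterization of $\nu^n$, which was a long-standing conjecture until the work of Ageev \cite{A}, Levin \cite{L} and Nag\'orko \cite{N}.
Our proof of uniqueness does not use their theorem.
We know of no earlier uniformization theorem that holds in all dimensions and assumes neither a group action nor a special metric in the gauge.

The equivalences that we construct are of power type.
By Bonk and Schramm \cite{BS}, such a map between the boundaries of visual Gromov hyperbolic spaces extends to a quasi-isometry.
Hence we obtain:

\begin{cor}
For each $n$, all visual geodesic Gromov hyperbolic spaces with $n$-standard boundary are quasi-isometric.
\end{cor}

The space $\NN^n$ is an inverse limit constructed by Bell and Nag\'orko \cite{BN2}, equipped with a natural metric.
Their embedding method \cite{BN1} shows that the standard gauge is also universal.

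\begin{thm}\label{thm:univ}
A bounded separable metric space embeds quasi-symmetrically into an $n$-standard space if and only if its Nagata dimension is at most $n$.
In that case it embeds into every $n$-standard space.
\end{thm}

We outline the proof of Theorem \ref{thm:main}.
Given $n$-standard spaces $X$ and $Y$, we approximate them at finer and finer variable scales by complexes that have covers with a common nerve.
We call these approximations \emph{charts}.
Each refinement makes the charts more complicated, whereas quasi-symmetry requires bounds independent of the number of refinements.
Three devices prevent the constants from accumulating.
\begin{enumerate}
\item A \emph{plate complex} turns a chart whose pieces have size $H$ into an approximation whose complexity is independent of $H$.
\item A \emph{fine retraction} realizes this approximation inside the space. It is nearly constant on balls along an embedded copy, and the radius of these balls is independent of the complexity.
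\item \emph{Folding} shows that the complexity does not affect the filling constant for spheres with large Lipschitz constant.
\end{enumerate}
Thus the complexity only determines how large $H$ must be, and $H$ does not influence the complexity.

Our fine maps are a uniform version of the $UV^{n-1}(\ep)$-maps of controlled topology.
The idea of improving highly connected maps to such maps is taken from that theory (see \cite{Be,BFM}), and the cell trading that we use is Whitehead's (see \cite{C}).
The folding is a corrugation in the spirit of Nash.
Homotopies with separate bounds in space and time are studied in \cite{CDMW}.

The paper is organized as follows.
Section \ref{sec:pre} collects facts on complexes and fine maps.
Section \ref{sec:scale} studies standard spaces at a variable scale.
In Section \ref{sec:ret} we construct fine retractions.
Sections \ref{sec:chart} and \ref{sec:plate} contain the two halves of the refinement step.
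In Section \ref{sec:unique} we prove that all $n$-standard spaces are equivalent.
In Section \ref{sec:model} we study $\NN^n$ and finish the proofs of Theorems \ref{thm:main} and \ref{thm:univ}.

\section{Preliminaries}\label{sec:pre}
\subsection{Conventions}
In Sections \ref{sec:pre}--\ref{sec:unique} we fix $n\ge1$ and two $n$-standard spaces $X$ and $Y$.

\emph{Maps and homotopies are uniformly continuous, and all assertions are uniform.}
This means the following.
When an assertion produces maps or positive numbers, the moduli of continuity or Lipschitz constants of the maps, and lower bounds for the numbers, depend only on $n$, $X$, $Y$ and the corresponding bounds for the given data.
They never depend on the particular complexes or scale functions involved.
The same reading applies to the definitions in this section.

The letter $C$ denotes varying constants that depend only on $n$ and on the constants $c$ of $X$ and $Y$ in Definition \ref{def:uc}.
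A number is \emph{small} if it lies below a threshold with the same dependence.
The letter $\Lambda$ denotes constants that may also depend on the given data.

A \emph{sphere} in a space is a map of $S^{k-1}$ into it, where $1\le k\le n$.
It \emph{bounds a disc} if it extends to $D^k$.
Given $f:A\to B$, the \emph{$f$-diameter} of a subset of $A$, or of a map into $A$, is the diameter of its image under $f$.
The \emph{tracks} of a homotopy are the paths of the individual points.

\subsection{Complexes}
A \emph{complex} is a countable simplicial complex, of dimension bounded in terms of $n$, with the $\ell^1$-metric on barycentric coordinates.
Two points at distance $t<2$ are within $t$ of a point on a common face of their simplices.
So moduli of continuity can be checked simplex by simplex.
A set of small diameter lies in an open star.
Hence a map between complexes has a simplicial approximation on a subdivision of bounded depth, to which it is joined by a straight-line homotopy.

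A map from a subset of a metric space into a complex $P$ extends over a uniform neighborhood of the subset.
Indeed, we extend it coordinatewise into $\ell^\infty$.
We then retract a point $x$ near $P$ to $P$ by normalizing the vector with coordinates $\max\{0,x_v-2d_\infty(x,P)\}$.

The \emph{mapping cylinder} of a simplicial map $g:A\to B$ is the union of $B$ and the simplices spanned by $e\cup g(e)$, for $e$ a simplex of $A$.
It contains $A$ as a full subcomplex, and it deforms to $B$ along straight lines.

\subsection{Fine Maps}
A \emph{pair} $(P,Q)$ consists of a complex of dimension at most $n$ and a possibly empty subcomplex.

\begin{df}
A map $f:A\to B$ is \emph{$\ep$-fine} if, for every pair $(P,Q)$ and all maps $u:Q\to A$ and $v:P\to B$ with $fu=v|_Q$, there is an extension $\bar u:P\to A$ of $u$ with $d(f\bar u,v)\le\ep$.
The rule giving the modulus of $\bar u$ in terms of those of $u$ and $v$ is called the \emph{lifting data} of $f$.
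\end{df}

If $f$ is $\ep$-fine, and $g$ is $\ep'$-fine with modulus $\omega$, then $gf$ is $(\ep'+\omega(\ep))$-fine.

We call a space \emph{locally connected} if for every $\ep>0$ there is $\delta>0$ such that each sphere of diameter at most $\delta$ bounds a disc of diameter at most $\ep$.
We call it \emph{linearly locally connected} if $\ep=C\delta$ works for all small $\delta$.
Complexes have this property, even for spheres of any bounded dimension.

\begin{lem}\label{lem:ext}
Let $(P,Q)$ be a pair, and let $\ep$ be small.
\begin{enumerate}
\item Let $B$ be locally connected, and let $v:P\to B$. A map $u:Q\to B$ that is sufficiently close to $v|_Q$ has an extension $\bar u$ as close to $v$ as desired. If $B$ is linearly locally connected, and $d(u,v)\le\xi$ on $Q$ for a small map $\xi:P\to\rr$ with positive infimum, then we can achieve $d(\bar u,v)\le C\xi$.
\item Let $B$ be linearly locally connected, and let $f:A\to B$ be $\ep$-fine. Then lifting problems with $d(fu,v|_Q)\le\ep$ can be solved with error $C\ep$, and maps $\ep$-close to $f$ are $C\ep$-fine. Moreover,
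\begin{itemize}
\item[(S)] each sphere in $A$ of small $f$-diameter $s$ bounds a disc of $f$-diameter at most $C(s+\ep)$.
\end{itemize}
\item A map with $\ep$-dense image that satisfies \textup{(S)} is $C\ep$-fine.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) and (3), subdivide $P$ until the given maps are almost constant on simplices.
Define $\bar u$ at the vertices outside $Q$, and extend it over the skeleta in turn.
For (2), use (1) to replace $v$ by a nearby extension of $fu$.
To get (S), fill the image of the sphere in $B$ and lift the disc.
\end{proof}

Applied to products with an interval, (1) and (2) also give homotopies with short tracks between nearby maps of complexes of dimension less than $n$.

\subsection{Attaching Cells}
An adjunction space carries the quotient metric.
Before forming it, we enlarge the metrics on the attached pieces by a concave function so that the attaching maps become $1$-Lipschitz.
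If the attaching maps are Lipschitz, we use a linear function.
The base is then isometrically embedded.
A map or homotopy defined on the adjunction space is uniformly continuous, or Lipschitz, if it is uniformly so on the base and the pieces.
A \emph{round} of attachments attaches countably many pieces at once.

\begin{lem}\label{lem:cell}
Let $L'$ be obtained from $L$ by a round of cells of bounded dimension.
\begin{enumerate}
\item If $L$ is locally connected, then so is $L'$.
\item If $L'$ is built from a complex by boundedly many Lipschitz rounds, then maps of discs into $L'$ have Lipschitz approximations, unchanged on a subcomplex where they are already Lipschitz.
\item A map $u$ of a complex into $L'$ can be deformed off any collection of open cells whose dimensions exceed that of the domain. Points move only within those cells. If the attachments are Lipschitz and $u$ is a $\lambda$-Lipschitz sphere or disc, with $\lambda\ge1$, then the homotopy is $\Lambda\lambda$-Lipschitz in space and $\Lambda$-Lipschitz in time, with $\Lambda$ independent of $\lambda$.
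\end{enumerate}
\end{lem}
\begin{proof}
A set of sufficiently small diameter either lies in a small ball inside an open cell, or lies near $L$.
In the second case the radial retraction of the cells deforms it into $L$ with short tracks.
This proves (1).
It also shows by induction that small sets in (2) have Lipschitz contractions with short tracks, so (2) follows by induction over skeleta.

For (3), triangulate the domain finely, with mesh $1/(\Lambda\lambda)$ in the Lipschitz case.
Over the inner half of each cell, replace $u$ by a nearby map that is affine on simplices and sends vertices to a fixed finite net.
Interpolate linearly with a cutoff function.
The result misses a fixed ball in the cell, and we push radially away from that ball.
\end{proof}

An \emph{expansion} is the attachment of a ball along one hemisphere of its boundary, that is, of a cone over a disc.
It deforms to its base by a Lipschitz homotopy.

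\begin{lem}[Cell trading]\label{lem:trade}
Let $A$ be a subcomplex of a complex $K$, and let $m\le n$.
Let $\chi$ be a map on $K$ for which simplices have $\chi$-diameter at most a small $\ep$.
Assume that every map $(D^k,S^{k-1})\to(K,A)$ with $0\le k\le m$ and small $\chi$-diameter $s$ deforms into $A$, relative to the boundary, by a homotopy of $\chi$-diameter at most $C(s+\ep)$.
Then there is a space $\hat K\supset K$ with the following two descriptions.
\begin{enumerate}
\item It is obtained from $K$ by $m+1$ rounds of cylinders $D^j\times[0,1]$, attached along $D^j\times\{0\}$.
\item It is obtained from $A$ by $m+1$ rounds of expansions, followed by cells of dimension greater than $m$, attached in order of dimension.
\end{enumerate}
All attaching maps are Lipschitz.
If $\chi$ is extended by collapsing the cylinders, then all attached pieces have $\chi$-diameter at most $C\ep$.
\end{lem}
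\begin{proof}
Start with $(K_0,A_0)=(K,A)$.
Suppose that $K_j$ is obtained from $K$ by cylinders, that $A_j$ is obtained from $A$ by expansions, and that $K_j$ is a CW complex relative to $A_j$ with cells of dimension at least $j$.
The spaces $A_j$ and $K_j$ deform to $A$ and $K$ with tracks of $\chi$-diameter at most $C\ep$.
So $(K_j,A_j)$ satisfies the hypothesis too.

For each relative $j$-cell $e$ we therefore find $b:D^{j+1}\to K_j$ that is the characteristic map of $e$ on the upper hemisphere and sends the lower hemisphere into $A_j$.
By Lemma \ref{lem:cell} we may take $b$ Lipschitz, with values in the relative $(j+1)$-skeleton.
Attach $D^{j+1}\times[0,1]$ along $b$, for every $e$, to obtain $K_{j+1}$.
The side and the top of this cylinder form a $(j+1)$-cell $e'$, and its interior is a $(j+2)$-cell.
The union $e\cup e'$ is an expansion of $A_j$.
Adding all these expansions to $A_j$ gives $A_{j+1}$, and the remaining cells have dimension at least $j+1$.
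Put $\hat K=K_{m+1}$.
\end{proof}

\section{Rescaled Spaces}\label{sec:scale}
We fix a small $\ep_0>0$.
It will be subject to finitely many requirements, each saying that some $C\ep_0$ is small.
What we prove for $Y$ applies also to $X$.

\begin{df}
A \emph{scale function} is a $1$-Lipschitz function $\rho:Y\to(0,\di Y/\ep_0]$ with positive infimum.
We denote by $Y_\rho$ the set $Y$ with the metric
\[
d_\rho(x,y)=\log\Bigl(1+\frac{d(x,y)}{\min\{\rho(x),\rho(y)\}}\Bigr).
\]
\end{df}

The triangle inequality follows from $\rho(y)\le\rho(x)+d(x,y)$, and so does $|\log\rho(x)-\log\rho(y)|\le d_\rho(x,y)$.
On the unit ball about $y$, the metric $d_\rho$ is comparable to $d/\rho(y)$.
Hence $Y_\rho$ is complete and linearly locally connected.

A compact set comes close to only finitely many members of a uniformly separated family of sets.
So the branching property gives:
\begin{itemize}
\item[(B)] For every $\ep>0$ there is $\delta>0$ such that a map of a simplex of dimension at most $n$ into $Y_\rho$, of small diameter, can be moved by at most $\ep$ to distance at least $\delta$ from any given compact set. The number $\delta$ does not depend on the modulus of the map.
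\end{itemize}

\begin{lem}\label{lem:nerve}
For every $\ep>0$ there are a complex $P$ of dimension at most $n$ and maps $\pi:Y_\rho\to P$ and $\iota:P\to Y_\rho$ such that $d_\rho(\iota\pi,\id)\le\ep$ and simplices have $\iota$-diameter at most $\ep$.
\end{lem}
\begin{proof}
By \cite[Proposition 2.5]{LS}, for every $r$ the space $Y$ has a cover by sets of diameter at most a constant times $r$, in $n+1$ colors, such that distinct sets of one color are $r$ apart.
The sets $\{2^i\le\rho<2^{i+1}\}$ with $i$ even are $\log2$ apart in $Y_\rho$.
So their union has such colored covers for $d_\rho$ at all sufficiently small scales.
The same holds for $i$ odd.

Cover the odd part at a much smaller scale than the even part.
Merge each odd set with the even set of the same color that lies near it, if there is one.
After a slight thickening we have a cover of $Y_\rho$ with multiplicity at most $n+1$, mesh at most $\ep/C$, and a definite Lebesgue number.
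Let $P$ be its nerve, and let $\pi$ be given by a Lipschitz partition of unity.
Let $\iota$ send each vertex into the corresponding set, and extend it over the skeleta.
\end{proof}

\begin{lem}\label{lem:good}
For every $\ep>0$ there are a complex $N$ of dimension at most $n$ and an $\ep$-fine map $f:N\to Y_\rho$ for which simplices have $f$-diameter at most $\ep$.
\end{lem}
\begin{proof}
Take $P,\pi,\iota$ for the tolerance $\ep/C$.
We build complexes $P=N_0\subset\dots\subset N_n$ and extend $\iota$ to a map $f$ on them, so that (S) holds in $N_j$ for spheres of dimension less than $j$.

Given $N_j$, the inclusion of its $(j-1)$-skeleton is homotopic to $\pi f$ with short tracks.
Each $j$-simplex $e$, together with $\pi f(e)$ and the homotopy on $\partial e$, forms a $j$-sphere.
Take a simplicial approximation of this sphere, form its mapping cylinder, and cone off the free end.
Attach the $(j+1)$-skeleton of the result.
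Doing this for every $e$ gives $N_{j+1}$, over which $f$ extends by local connectedness.

The homotopy now extends over the $j$-skeleton of $N_j$.
The attached finite complexes have finitely many isomorphism types and are $j$-connected relative to their bases.
Hence a sphere of dimension at most $j$ in $N_{j+1}$ deforms to a sphere $u$ in that skeleton, and then to $\pi fu$.
The latter bounds because $fu$ does.
Each step multiplies the bounds on $f$-diameters by at most $C$.
Now apply Lemma \ref{lem:ext}(3) to $N=N_n$.
\end{proof}

\begin{lem}[General position]\label{lem:gp}
Let $u:P\to Y_\rho$ be a map of a complex of dimension at most $n$, and let $\ep>0$.
There are $\delta>0$, a map $u'$ that is $\ep$-close to $u$, and a self-map $j$ of $Y_\rho$ that is $\ep$-close to the identity, such that disjoint simplices have $u'$-images at least $\delta$ apart and $d_\rho(j(Y),u'(P))\ge\delta$.
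\end{lem}
\begin{proof}
The assertion on $j$ follows from the other one, applied to the disjoint union of $P$ and a complex from Lemma \ref{lem:nerve}.

Subdivide $P$ so that simplices have $u$-diameter at most $\ep/C$, and list the simplices so that each comes after its faces.
Choose $\ep/C\gg\delta_{-1}\gg\delta_0\gg\dots\gg\delta_{2n}$ according to (B).
We define $u'$ one simplex at a time, so that disjoint simplices of dimensions $k$ and $l$ have images at least $\delta_{k+l}$ apart.

Let $e$ be the next simplex, of dimension $k$.
First extend $u'$ over $e$ by local connectedness; at a vertex, start with the value of $u$.
Then treat $l=0,\dots,n$ in turn.
Let $A$ be the compact union of the images of the earlier $l$-simplices disjoint from $e$, and put $s=\delta_{k+l-1}$.
The set $u'(\partial e)$ is at least $s$ away from $A$.
By (B), some map $u''$ on $e$ is $s/C$-close to $u'$ and stays $2\delta_{k+l}$ away from $A$.
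By Lemma \ref{lem:ext}(1) we can change $u'$ by at most $s/4$, keeping it on $\partial e$, so that it equals $u''$ wherever it was within $s/2$ of $A$.
It now stays $2\delta_{k+l}$ away from $A$, and the later changes add up to less than $\delta_{k+l}$.

Each simplex is changed only $n+1$ times, so the modulus on $e$ depends only on $k$.
\end{proof}

\begin{lem}\label{lem:emb}
Every map $P\to Y_\rho$ as above is approximated by embeddings $a$ with uniformly continuous inverse and the following property.
For every $\ep>0$, some self-map of $Y_\rho$ is $\ep$-close to the identity and has image at a positive distance from $a(P)$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:gp} to the successive barycentric subdivisions of $P$.
Let the tolerances decrease so fast that the changes after each step add up to less than a quarter of the number $\delta$ obtained at that step.
Pass to the limit.
\end{proof}

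\begin{lem}\label{lem:ridge}
Let $r$ be a map on $Y_\rho$, let $\emptyset\ne E\subset Y$, and let $0<\delta\le1$.
Assume that balls of radius $\delta$ centered in $E$ have $r$-diameter at most $\eta$.
Then there are $\delta'>0$ and a scale function $\rho'$ such that
\[
\delta'\rho\le\rho'\le\rho/4,\qquad \rho'=\delta\rho/100\ \text{ on }E,
\]
and unit balls of $Y_{\rho'}$ have $r$-diameter at most $\eta$.
\end{lem}
\begin{proof}
Put $\rho'=\max\{\delta'\rho,\ \delta\rho/100-d(\cdot,E)/2\}$, where $\delta'\le\delta/100$ is chosen according to the modulus of $r$.
The unit ball of $Y_{\rho'}$ about $y$ has $d$-radius at most $2\rho'(y)$.
If $\rho'(y)=\delta'\rho(y)$, we are done by the choice of $\delta'$.
Otherwise $d(y,E)<\delta\rho(y)/50$, and the ball lies in a $d_\rho$-ball of radius $\delta$ centered in $E$.
\end{proof}

\section{Fine Retractions}\label{sec:ret}
We first show that $Y_\rho$ can imitate attached cones.
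The height in a cone is encoded by a slowly varying function of the distance to an embedded complex.

\begin{lem}\label{lem:collar}
Let $L$ be locally connected.
Let $L'$ be obtained from $L$ by a round of expansions and cells of dimension greater than $n$.
For every $\ep>0$ there is $\delta>0$ such that each $\delta$-fine map $\phi:Y_\rho\to L$ gives rise to an $\ep$-fine map $\phi':Y_\rho\to L'$.
For each $y$, the points $\phi(y)$ and $\phi'(y)$ are either $\ep$-close to each other or both $\ep$-close to a single attached piece.
\end{lem}
\begin{proof}
\emph{Step 1: reduction to a cylinder.}
The pieces are cones over the components of a space $A$, attached by a map $\alpha:A\to L$.
Each component is a disc or a sphere of dimension at least $n$, so it is $(n-1)$-connected.

The quotient map $L\cup_\alpha(A\times[0,1])\to L'$ is $\ep'$-fine for every $\ep'>0$.
Indeed, a map into $L'$ lifts uniquely away from the cone points.
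Near them its $A$-coordinate extends by $(n-1)$-connectedness.

Let $P$ be the $n$-skeleton of a fine triangulation of $A$, and put $M=L\cup_\alpha(P\times[0,1])$.
Give $A\times[0,1]$ a fine product cell structure.
By Lemma \ref{lem:cell}, the space $M$ is locally connected, and its inclusion into the whole cylinder is as fine as we wish.
So it suffices to construct $\phi':Y_\rho\to M$.

\emph{Step 2: the map.}
Fix a large integer $J$.
Below, $o(1)$ denotes quantities that tend to $0$ with $\delta$, independently of the modulus of $\phi$.
Lift $\alpha|_P$ through $\phi$, and apply Lemma \ref{lem:emb} to get an embedding $a:P\to Y_\rho$ with $d(\phi a,\alpha)\le2\delta$.
Put $E=a(P)$, and extend $a^{-1}$ to a map $\pi$ from a uniform neighborhood of $E$ to $P$.

Choose $s_0$ so small that $\pi$ is defined within $s_0$ of $E$, and that $\phi$, $\pi$ and $\alpha\pi$ vary by at most $\delta$ on sets of diameter $2s_0$.
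Then choose $s_0\gg s_1\gg\dots\gg s_{J+1}$ such that:
\begin{itemize}
\item if $d_\rho(y,E)\le s_{i+1}$, then $d_\rho(y,a\pi y)\le s_i/C$;
\item some self-map $j_i$ is $s_i/C$-close to the identity and satisfies $d_\rho(j_i(Y),E)\ge2s_{i+1}$.
\end{itemize}
Let $t(y)$ be the piecewise linear function of $d_\rho(y,E)$ that equals $i/J$ at $s_i$ for $0\le i\le J$, equals $0$ above $s_0$, and equals $1$ below $s_J$.
Put
\[
\psi(y)=\begin{cases}\phi(y)&\text{if }t(y)=0,\\ (\pi y,t(y))&\text{if }t(y)>0.\end{cases}
\]
The function $\psi$ may be discontinuous, but it oscillates by $o(1)$ on sets of sufficiently small diameter.
By Lemma \ref{lem:nerve} and the local connectedness of $M$, there is a map $\phi':Y_\rho\to M$ within $o(1)$ of $\psi$.
It satisfies the last assertion of the lemma.

\emph{Step 3: lifting.}
Let $(Z,Q)$ be a pair, and let $u:Q\to Y_\rho$ and $v:Z\to M$ satisfy $\phi'u=v|_Q$.
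Write $v_t$ for the height of $v$, $v_P$ for its $P$-coordinate, and $v_L$ for its projection to $L$.
For $\delta$ small enough, $|t(u)-v_t|\le1/J$ on $Q$.
After subdividing, choose a subcomplex $Z_1$ with
\[
\{v_t\ge5/J\}\subset Z_1\subset\{v_t\ge4/J\}.
\]
Choose $w:Z_1\to P$ that is within $o(1)$ of $v_P$ and equals $\pi u$ on $Q\cap Z_1$.

At points of $Q\cap Z_1$ with $v_t\ge i/J$, where $i\ge4$, we have $d_\rho(u,aw)\le s_{i-2}/C$.
Apply Lemma \ref{lem:ext}(1), with $\xi$ a function of $v_t$.
It extends $u$ over $Z_1$ so that
\begin{equation}\label{eq:deep}
d_\rho(u,aw)\le s_{i-3}\quad\text{wherever }v_t\ge i/J\qquad(i\ge4).
\end{equation}
Now $\phi u$ is within $o(1)$ of $v_L$ on $Q\cup Z_1$.
Since $\phi$ is $\delta$-fine and $L$ is locally connected, $u$ extends over $Z$ with the same property.

The map $u$ may still come too close to $E$.
We correct it for $i=0,\dots,J-3$ in turn.
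At points of $Q$ with $v_t\le(i+1)/J$ we have $d_\rho(u,E)\ge s_{i+2}$.
So the set
\[
F_i=\{v_t\le i/J,\ d_\rho(u,E)\le s_{i+3}\}
\]
is at a definite distance from $Q\cup\{v_t\ge(i+1)/J\}$.
We change $u$ by at most $s_{i+3}/4$ so that it becomes $j_{i+3}u$ on $F_i$ and is unchanged on the latter set.
Afterwards $d_\rho(u,E)\ge2s_{i+4}$ on $\{v_t\le i/J\}$, and the later changes add up to less than $s_{i+4}$.
Thus the final map $\bar u$ satisfies $t(\bar u)\le v_t+5/J$.

A point with $v_t\ge i/J$ has moved by less than $s_{i+3}$.
So \eqref{eq:deep} gives $t(\bar u)\ge v_t-5/J$.
Moreover, $\phi\bar u$ is within $o(1)$ of $v_L$ on $Z$, and $\pi\bar u$ is within $o(1)$ of $v_P$ on $Z_1$.
Hence $\phi'\bar u$ is as close to $v$ as required if $J$ is large and $\delta$ is small enough.
\end{proof}

The essential part of the next proposition is (3).

\begin{prop}\label{prop:ret}
Let $W$ be a complex of dimension at most $n$, and let $f:W\to Y_\rho$ be $C\ep_0$-fine, with modulus $\omega$ and lifting data $\Omega$.
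Let $\eta>0$ be sufficiently small in terms of $\omega$.
Then there are maps $h:W\to Y_\rho$ and $r:Y_\rho\to W$, and $\delta>0$, such that:
\begin{enumerate}
\item $r$ is $C\eta$-fine, and $d_\rho(fr,\id)\le C\ep_0$;
\item $r$ sends the ball of radius $\delta$ about $h(w)$ into the ball of radius $C\eta$ about $w$, for every $w\in W$;
\item $\delta$ and the modulus of $h$ depend on $\omega$ and $\eta$, but not on $\Omega$.
\end{enumerate}
\end{prop}
\begin{proof}
We take $\eta$ so small that sets of diameter $C\eta$ have $f$-diameter at most $\ep_0$.
Subdivide $W$ to mesh at most $\eta$, keeping its original metric.

\emph{Step 1: a retraction that need not be fine.}
By Lemma \ref{lem:gp}, some $h_0$ is $\ep_0$-close to $f$ and sends disjoint simplices at least $\delta_1$ apart, where $\delta_1\le\ep_0$.
Take $P,\pi,\iota$ from Lemma \ref{lem:nerve} for the tolerance $\delta_1/100$.
Let $Q\subset P$ be spanned by the vertices $x$ such that $\iota(x)$ is within $\delta_1/4$ of some point $h_0(w_x)$.
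For adjacent vertices the points $w_x$ are within $2\eta$ of each other.
So $x\mapsto w_x$ extends to a map $u:Q\to W$ for which simplices have $u$-diameter at most $C\eta$.

Since $f$ is fine, $u$ extends over $P$ with $d_\rho(fu,\iota)\le C\ep_0$.
Put $r_0=u\pi$.
Then $d_\rho(fr_0,\id)\le C\ep_0$, and $r_0$ sends the ball of radius $\delta_1/8$ about $h_0(w)$ into the ball of radius $C\eta$ about $w$.

\emph{Step 2: a reserved copy of $W$.}
Apply Lemma \ref{lem:ridge} to $r_0$ and $h_0(W)$, and call the new scale function $\rho_1$.
Unit balls of $Y_{\rho_1}$ have $r_0$-diameter at most $C\eta$.
The modulus of $h_0:W\to Y_{\rho_1}$ is independent of $\Omega$.
Lemma \ref{lem:gp}, applied in $Y_{\rho_1}$ with tolerance $\delta_1/16$, gives $h$ near $h_0$ and $j$ near the identity with
\[
d_{\rho_1}(h(W),j(Y))\ge\delta_2 .
\]
Both $\delta_2$ and the modulus of $h$ are independent of $\Omega$.

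Composing the map of Lemma \ref{lem:good} with $j$, we get a $C\ep_0$-fine map $f_N:N\to Y_{\rho_1}$ whose image stays $\delta_2$ away from $h(W)$.
After subdividing $N$, let $g:N\to W$ be a simplicial approximation of $r_0f_N$.
Lift $h_0$ through $f_N$ to $b:W\to N$.
Then $gb$ is $C\eta$-close to the identity.

\emph{Step 3: trading.}
Let $K$ be the mapping cylinder of $g$, with retraction $p:K\to W$, and put $\chi=fp:K\to Y_\rho$.
On $N$ the map $\chi$ is $C\ep_0$-close to $f_N$.
We verify the hypothesis of Lemma \ref{lem:trade} for $(K,N)$ and $m=n$.
All homotopies in this step have tracks of $\chi$-diameter at most $C\ep_0$.

There is a homotopy $G$ from $\id_K$ to $\psi=bp:K\to N$.
Let $v:(D^k,S^{k-1})\to(K,N)$ have boundary $u$.
Relative to the boundary, $v$ is homotopic to $\psi v$ preceded by the homotopy $Gu$.
So it suffices to deform $Gu$ into $N$ with its ends fixed.
Since $f_N$ is fine and $k\le n$, there is a homotopy $\gamma$ in $N$ from $u$ to $\psi u$.
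Applying $G$ to $\gamma$ and to $Gu$ gives, with fixed ends,
\[
\gamma\cdot G\psi u\simeq Gu\cdot\psi\gamma,\qquad G\psi u\simeq\psi Gu.
\]
Hence $Gu\simeq\gamma\cdot\psi Gu\cdot(\psi\gamma)^{-1}$, and the right side lies in $N$.

We obtain $\hat K$.
Put $L=Y_\rho\cup_{f_N}\hat K$.
Extend $r_0f_N$ to a map $K\to W$ that is $C\eta$-close to $p$, and then to $\hat K$ by collapsing the cylinders.
Together with $r_0$ this defines $R:L\to W$.

\emph{Step 4: $R$ is $C\eta$-fine.}
The image of $R$ is $C\eta$-dense.
By Lemma \ref{lem:ext}(3), it suffices to deform each sphere in $L$ into $W\subset K$ with tracks of $R$-diameter at most $C\eta$.

First collapse $\hat K$ to $K$.
Next deform $K$ within its simplices, fixing $N$, so that the points with weight at least $1/2$ on $N$ land in $N$.
After subdivision, the domain of the sphere is a union of two subcomplexes $Q_1$ and $Q_2$ with the following properties.
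On $Q_1$ the sphere comes from a map into $K$ that sends $Q_1\cap Q_2$ into $N$.
On $Q_2$ it takes values in $Y$.

Lift it over $Q_2$ through $f_N$, relative to $Q_1\cap Q_2$.
This changes it by a homotopy with tracks of $d_{\rho_1}$-diameter at most $C\ep_0\le1$.
The sphere now comes from a sphere in $K$, which we deform to $W$.

\emph{Step 5: conclusion.}
The space $L$ is built from $Y_\rho$ by boundedly many rounds as in Lemma \ref{lem:collar}.
Apply that lemma to each round, starting with the identity of $Y_\rho$ and choosing the tolerances backwards from the last round.
We obtain a map $\phi:Y_\rho\to L$ that is as fine as we wish.
Put $r=R\phi$.

Then $r$ is $C\eta$-fine.
The attached pieces have $fR$-diameter at most $C\ep_0$, which gives the rest of (1).
If $d_{\rho_1}(y,h(W))\le\delta_2/2$, then $y$ is at a definite distance from all attached pieces.
So we can ensure that $r(y)$ is $\eta$-close to $r_0(y)$.
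On $h(W)$ the ratio $\rho_1/\rho$ is comparable to $\delta_1$.
This gives (2) and (3).
\end{proof}

\section{Charts and Frames}\label{sec:chart}
\subsection{Folded Homotopies}
From now on every map of $S^0$ counts as $\lambda$-Lipschitz, for every $\lambda$.
In the next lemma it is important that $C$ does not depend on $\Lambda$.

\begin{lem}[Folding]\label{lem:fold}
For every $\Lambda\ge1$ there is $H_0$ with the following property.
Let $T$ be a metric space, let $k\le n$, and let $\lambda\ge H_0$.
Suppose that $F:S^{k-1}\times[0,1]\to T$ is $\Lambda\lambda$-Lipschitz in space and $\Lambda$-Lipschitz in time, and that $F_0$ and $F_1$ are $\lambda$-Lipschitz.
Then $F_0$ and $F_1$ are joined by a $C\lambda$-Lipschitz homotopy in the image of $F$.
\end{lem}
\begin{proof}
Put $m_0(x,t)=\min\{1,8|t-\frac12-\frac14\sin2\pi x|\}$, and
\[
p_0(x,t)=\int_0^xm_0(z,t)\,dz\Big/\int_0^1m_0(z,t)\,dz .
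\]
The function $p_0(x,t)-x$ is Lipschitz, is periodic in $x$, and vanishes for $t=0,1$.
Given $\gamma>0$, let $p(x,t)=wp_0(x/w,t)$ with $w>0$ so small that $|p-x|\le\gamma$ and $|\partial_tp|\le\gamma$.
We have $|\partial_xp|\le C$, and $\partial_xp$ vanishes on a sine curve that separates $t=0$ from $t=1$.
Let $q(x,t)$ be a function that passes from $0$ to $1$ across a neighborhood of this curve on which $|\partial_xp|\le\gamma$.
It has some Lipschitz constant $B(\gamma)$.

Extend $F$ radially to a neighborhood of $S^{k-1}$ in $\rr^k$.
Replace it by
\[
F\bigl(p(x_1,t),x_2,\dots,x_k,q(x_1,t)\bigr).
\]
The ends and the Lipschitz bounds in $x_2,\dots,x_k$ do not change.
If the old Lipschitz constant in time was $\tau$, then the new one is at most
\[
\tau'=C\gamma\Lambda\lambda+B(\gamma)\tau.
\]
Where $0<q<1$, the speed in the direction $x_1$ is also at most $\tau'$.
Elsewhere the map factors through $F_0$ or $F_1$, so this speed is at most $C\lambda$.

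Do the same for $x_2,\dots,x_k$, using parameters $\gamma_1,\dots,\gamma_k$ in the $k$ steps.
Choose first $\gamma_k$, then $\gamma_{k-1},\dots,\gamma_1$, and finally $H_0$, so that every $\tau'$ is at most $\lambda$.
\end{proof}

\subsection{From Frames to Charts}
Let $H,\Gamma\ge1$.
We call a subset of a metric space \emph{$(H,\Gamma)$-filling} if, for all $\lambda\ge H$, each $\lambda$-Lipschitz sphere in it bounds a $\Gamma\lambda$-Lipschitz disc in it.
For an indexed family of sets $T_v$ and a finite non-empty set $\tau$ of indices, we write $T_\tau=\bigcap_{v\in\tau}T_v$.

\begin{df}
A \emph{chart} of $Y_\rho$ with data $(\Phi,\Gamma,H)$ consists of a metric space $T$, a map $f:T\to Y_\rho$, and a point-finite cover $\{T_v\}$ of $T$, such that:
\begin{itemize}
\item[(C1)] $f(T)$ is $\ep_0$-dense, and each subset of $T$ of diameter at most $1$ has $f$-diameter at most $\ep_0$ and lies in some $T_v$;
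\item[(C2)] for $\lambda\ge1$, each $\lambda$-Lipschitz sphere in $T$ of small $f$-diameter $s$ bounds a $\Phi(\lambda)$-Lipschitz disc of $f$-diameter at most $C(s+\ep_0)$;
\item[(C3)] each non-empty $T_\tau$ is $(H,\Gamma)$-filling.
\end{itemize}
\end{df}

\begin{df}
A \emph{frame} of $Y_\rho$ with data $(\omega,\Omega,H)$ consists of a complex $W$ of dimension at most $n$, a map $f:W\to Y_\rho$, and a point-finite cover by full subcomplexes $W_\beta$, such that:
\begin{itemize}
\item[(F1)] $f$ has modulus $\omega$ and is $C\ep_0$-fine with lifting data $\Omega$, and simplices have $f$-diameter at most $C\ep_0$;
\item[(F2)] for each simplex $e$, the faces $e\cap W_\beta$ are totally ordered by inclusion;
\item[(F3)] each non-empty intersection $W_\kappa$ is $(H,C)$-filling.
\end{itemize}
\end{df}

The constant in (C2) is the one produced in Proposition \ref{prop:chart}, and it does not depend on those in (F1) and (F3).
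The latter are the ones produced in Proposition \ref{prop:frame}.

\begin{prop}\label{prop:chart}
For every $\omega$ there are $\Phi$ and $\Gamma$, and then for every $\Omega$ there are $H_1$ and $\delta'>0$, with the following property.
Let $(W,f,\{W_\beta\})$ be a frame of $Y_\rho$ with data $(\omega,\Omega,H)$, where $H\ge H_1$.
Then there are a scale function $\rho'$ with $\delta'\rho\le\rho'\le\rho/4$ and a chart $(T,f',\{T_\beta\})$ of $Y_{\rho'}$ with data $(\Phi,\Gamma,H)$.
The covers $\{T_\beta\}$ and $\{W_\beta\}$ have the same nerve, and $f'(T_\beta)$ lies in the $C\ep_0$-neighborhood of $f(W_\beta)$ in $Y_\rho$.
\end{prop}
\begin{proof}
\emph{Step 1: the space.}
Fix a small $\eta$, depending on $\omega$, and take $h$ and $r$ from Proposition \ref{prop:ret}.
Apply Lemma \ref{lem:ridge} to $r$ and $h(W)$ to get $\rho'$.
Unit balls of $Y_{\rho'}$ have $r$-diameter at most $C\eta$.
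By Proposition \ref{prop:ret}(3), the modulus of $h:W\to Y_{\rho'}$ is independent of $\Omega$.

Let $f':N\to Y_{\rho'}$ be given by Lemma \ref{lem:good} for the tolerance $\ep_0$.
Lift $h$ to $N$, and take a simplicial approximation $g:W'\to N$.
The depth of the subdivision $W'$ of $W$ is independent of $\Omega$.
Let $K$ be the mapping cylinder of $g$, and extend $f'$ over $K$ by the retraction to $N$.
Put $\chi=rf':K\to W$.

Simplices have $\chi$-diameter at most $C\eta$.
The map $\chi$ satisfies (S) with tolerance $C\eta$, and on $W'$ it is $C\eta$-close to the identity.
Consider a map $(D^k,S^{k-1})\to(K,W')$ with $k\le n-1$ and small $\chi$-diameter.
Its boundary bounds a nearby disc in $W'$; for $k=0$ we take the value of $\chi$ as this disc.
The two discs form a sphere, which bounds in $K$ by (S).
So Lemma \ref{lem:trade} applies with $m=n-1$.

Let $T=\hat K$, metrized as in the first description of that lemma, with cylinders of height $1$.
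Extend $f'$ by collapsing the cylinders.
Whatever their attaching maps are, these collapses are $1$-Lipschitz in space and in time.
So $T$ deforms to $N$ by a $C$-Lipschitz homotopy that preserves $f'$.
Multiply the metric of $T$ by a constant, independent of $\omega$ and $\Omega$, so that sets of diameter $1$ have $f'$-diameter at most $\ep_0$.
Condition (C2) now follows from (S) for $N$ and simplicial approximation, with $\Phi$ independent of $\Omega$.
We also record that
\begin{equation}\label{eq:incl}
\text{the Lipschitz constant of $W=W'\subset T$ is independent of $\Omega$.}
\end{equation}

\emph{Step 2: the cover.}
Let $w_\kappa$ be the sum of the barycentric coordinates of $W$ at the vertices of $W_\kappa$, and put $W_\kappa^+=\{w_\kappa\ge1/2\}$.
By (F2) we have $w_\kappa=\min_{\beta\in\kappa}w_\beta$, and hence $W_\kappa^+=\bigcap_{\beta\in\kappa}W_\beta^+$.

In the second description of Lemma \ref{lem:trade}, the space $T$ is built from $W$ by boundedly many rounds of expansions and cells of dimension at least $n$.
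To define $T_\beta$, start with $W^+_\beta$.
In each round, add the pieces whose attaching maps land in the part of $T_\beta$ already constructed.
Then $T_\kappa$ is built from $W^+_\kappa$ by the same rule.
Every piece has a non-empty base, so the nerves agree.

The pieces have $\chi$-diameter at most $C\eta$.
Hence $\chi(T_\beta)$ lies within $C\eta$ of $W^+_\beta$, where $w_\beta>0$.
This shows that the cover is point-finite.
Together with $d_\rho(fr,\id)\le C\ep_0$, it also gives the last assertion of the proposition.

A subset of $T$ of diameter at most $1$ has its $\chi$-image within $C\eta$ of some $w\in W$.
Choose $\beta$ with $w\in W_\beta$.
By induction on $i$, the set $T_\beta$ contains every point that is present after $i$ rounds and whose $\chi$-image is within $1/4-iC\eta$ of $w$.
This completes (C1).

\emph{Step 3: filling.}
Let $u$ be a $\lambda$-Lipschitz sphere in $T_\kappa$, with $\lambda\ge H$.
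Push it off the cells by Lemma \ref{lem:cell}(3), and retract the expansions.
This deforms it within $T_\kappa$ into $W_\kappa^+$, with tracks of $\chi$-diameter at most $C\eta$.
Then deform $W_\kappa^+$ linearly to $W_\kappa$.

The resulting sphere $u_1$ may have a large Lipschitz constant.
However, it sends sets of diameter $1/\lambda$ to sets of diameter at most $C\eta$ in $W$, because $\chi u$ does.
Hence $u_1$ has a simplicial approximation $u_2$ in $W_\kappa$ on a triangulation of bounded shape and mesh $1/(C\lambda)$.
The map $u_2$ is $C\lambda$-Lipschitz into $W$.

The homotopy from $u$ to $u_2$ is $\Lambda\lambda$-Lipschitz in space and $\Lambda$-Lipschitz in time, where $\Lambda$ depends on $\Omega$ but not on $\lambda$ or $H$.
By \eqref{eq:incl}, its ends are $\Gamma_1\lambda$-Lipschitz, with $\Gamma_1$ independent of $\Omega$.
If $H_1$ is large in terms of $\Lambda$, then Lemma \ref{lem:fold} gives a $C\Gamma_1\lambda$-Lipschitz homotopy in $T_\kappa$.
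Finally, fill $u_2$ by (F3), and use \eqref{eq:incl} again.
This proves (C3) with $\Gamma$ independent of $\Omega$.
\end{proof}

\section{Plate Complexes}\label{sec:plate}
We call a chart or frame of $X_{\rho^X}$ and one of $Y_{\rho^Y}$ \emph{matched} if their covers have the same index set and the same nerve.
In this section we prove the following.
Its point is that $\Omega$ does not depend on $H$.

\begin{prop}\label{prop:frame}
There is a modulus $\omega$, and for all $\Phi$ and $\Gamma$ there is $\Omega$, with the following property for every $H\ge1$.
Matched charts $T^X,T^Y$ with data $(\Phi,\Gamma,H)$ give rise to matched frames $W^X,W^Y$ with data $(\omega,\Omega,H)$, for the same scale functions.
For each index $\beta$ of the frames there is an index $v$ of the charts such that the images of $W^X_\beta$ and $W^Y_\beta$ lie in the $C\ep_0$-neighborhoods of the images of $T^X_v$ and $T^Y_v$, respectively.
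\end{prop}

\subsection{Construction}
Let $\rr^\infty$ be the space of finitely supported sequences.
A \emph{polytope} is the convex hull of a finite non-empty subset of $\rr^\infty$.

\begin{df}
A \emph{plate} in a metric space $T$ is a triple $O=(\Pi,\nu,\sigma)$, where $\Pi$ is a polytope, $\nu$ is a seminorm on the span of $\Pi-\Pi$, and $\sigma:\Pi\to T$ satisfies $d(\sigma x,\sigma y)\le\nu(x-y)$.
The \emph{size} of $O$ is the $\nu$-diameter of $\Pi$.
We write $O_1\le O_2$ if $\Pi_1\subset\Pi_2$, if $\sigma_2$ extends $\sigma_1$, and if $\nu_2\le\nu_1$ on $\Pi_1-\Pi_1$.
\end{df}

Let $\mathcal B$ be the set of pairs $\beta=(O,O')$ of plates of size at most $H$, in $T^X$ and $T^Y$ respectively, whose images lie in $T^X_v$ and $T^Y_v$ for a common index $v$.
We order $\mathcal B$ componentwise.

We describe $W=W^X$.
The frame $W^Y$ is defined in the same way from the second plates.
Let $\mathcal V$ be the set of pairs $(\beta,q)$, where $\beta=(O,O')\in\mathcal B$ and $q$ is a polytope in that of $O$, of $\nu$-diameter at most $1$.
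We order $\mathcal V$ componentwise, using inclusion for $q$.
Let $\mathcal W$ be the set of pairs $(\kappa,q)$, where $\kappa$ is a finite non-empty chain in $\mathcal B$ and $(\min\kappa,q)\in\mathcal V$.
We put
\[
(\kappa_1,q_1)\le(\kappa_2,q_2)\quad\text{if}\quad\kappa_1\supset\kappa_2\ \text{ and }\ q_1\subset q_2 .
\]
Let $W$ be the $n$-skeleton of the order complex of $\mathcal W$, and let $W_\beta$ be spanned by the vertices with $\beta\in\kappa$.
We pass to countable subsets at the end of the section.

Condition (F2) holds because the chains $\kappa$ decrease along a simplex.
An intersection $W_\kappa$ is non-empty exactly when $\kappa$ is a chain.
So the two covers have the same nerve.

Let $f:T^X\to X_{\rho^X}$ be the map of the chart.
Send a vertex $(\kappa,q)$ to a point of $f\sigma(q)$, where $\sigma$ belongs to the first plate of $\min\kappa$.
By (C1), the vertices of a simplex go to points within $\ep_0$ of each other.
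Extending over the skeleta gives a map $f_W$ for which simplices have diameter at most $C\ep_0$.
Its modulus $\omega$ is independent of $\Phi$, $\Gamma$ and $H$.
One-point plates show that its image is $C\ep_0$-dense.
The last assertion of Proposition \ref{prop:frame} is clear from the definition of $\mathcal B$.
It remains to prove (F3), and (S) for $f_W$.

We use the following elementary facts.
A \emph{labelling} of a regular cell complex is an order-preserving function from its poset of cells to a given poset.
It induces a simplicial map from the barycentric subdivision to the order complex.
By simplicial approximation, every sphere in $W$ is homotopic to one induced by a labelling of a fine triangulation.
Now let $\Sigma'$ subdivide $\Sigma$, and let $\xi'$ and $\xi$ be labellings with $\xi'(e')\le\xi(e)$ whenever $e'\subset e$.
Then they are joined by a labelling of a collar: we subdivide one end of $\Sigma\times[0,1]$ and label $e\times[0,1]$ by $\xi(e)$.
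We call such labellings \emph{comparable}.

\subsection{Filling the Intersections}
\begin{lem}\label{lem:F3}
Each non-empty $W_\kappa$ is $(H,C)$-filling.
\end{lem}
\begin{proof}
Let $(\Pi,\nu,\sigma)$ be the first plate of $\min\kappa$.
Let $u$ be a $\lambda$-Lipschitz sphere in $W_\kappa$, with $\lambda\ge H$.
Take a triangulation of the disc of bounded shape and mesh $1/(C\lambda)$.
Replace $u$ by a labelling $(\kappa_e,q_e)$ of the boundary.
Since $\kappa_e\supset\kappa$, it is comparable to $(\kappa,q_e)$.

Choose $a(x)\in q_x$ at each boundary vertex $x$, and extend $a$ affinely over the boundary simplices.
Then $a(e)\subset q_e$, so $a$ is $C\lambda$-Lipschitz for $\nu$.
The convex set $\Pi$ has $\nu$-diameter at most $H\le\lambda$.
Hence coning and affine interpolation extend $a$ to a $C\lambda$-Lipschitz map of the disc into $\Pi$, affine on simplices.

After boundedly many barycentric subdivisions, every $a(e)$ has $\nu$-diameter at most $1$.
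Then $(\kappa,a(e))$ is a labelling of the disc, and on the boundary it is comparable to $(\kappa,q_e)$.
The disc and all the collars are $C\lambda$-Lipschitz.
\end{proof}

\subsection{Fineness}
\begin{lem}\label{lem:F1}
The map $f_W$ satisfies \textup{(S)} with tolerance $C\ep_0$.
The modulus of the disc depends on $\Phi$, $\Gamma$ and the modulus of the sphere, but not on $H$.
\end{lem}
\begin{proof}
In this proof, all bounds and the constants $\Lambda$ are independent of $H$.
Replace the sphere by a labelling $(\kappa_e,q_e)$ of a triangulation $\Sigma$ with boundedly many simplices.
We realize $\Sigma$ as the boundary of a convex polytope $D\subset\rr^k$ with $0$ in its interior.

\emph{Step 1: reduction to $\mathcal V$.}
It suffices to extend $(\min\kappa_e,q_e)$ to a $\mathcal V$-labelling $(\beta_e,q_e)$ of a disc with boundedly many cells.
Indeed, assign to a flag of cells $e_0\subset\dots\subset e_l$ the element
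\[
(\{\beta_{e_0},\dots,\beta_{e_l}\},q_{e_0})\in\mathcal W.
\]
This assignment reverses inclusion of flags, so it induces a simplicial map of the second barycentric subdivision into $W$.
On the boundary it is greater than or equal to $(\kappa_{e_0},q_{e_0})$, which induces a simplicial approximation of the given sphere.

Restricting the first plate of $\min\kappa_e$ to $q_e$ gives a comparable labelling.
So we may assume that $q_e$ is the whole polytope of the first plate.
We now have labels $(O_e,O'_e)\in\mathcal B$ on $\Sigma$, where $O_e$ has size at most $1$.
We seek labels of the same kind on a disc.

\emph{Step 2: two discs with common indices.}
Choose $a,a':\Sigma\to\rr^\infty$, affine on simplices, with $a(e)\subset\Pi_e$ and $a'(e)\subset\Pi'_e$.
On $e$, the map $a$ is $\Lambda$-Lipschitz for $\nu_e$, and $a'$ is $\Lambda H$-Lipschitz for $\nu'_e$.
So $u=\sigma_ea$ and $u'=\sigma'_ea'$ define a $\Lambda$-Lipschitz sphere in $T^X$ and a $\Lambda H$-Lipschitz sphere in $T^Y$.

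Write $D$ as the union of a collar $\Sigma\times[0,1]$ and an inner disc $D_0$.
Extend $u$ constantly along the collar, and over $D_0$ by (C2).
Triangulate $D_0$ with boundedly many simplices, refining $\Sigma$ on its boundary, so that simplices have $u$-diameter at most $1$.

We assign a set of indices to every cell.
To $e\in\Sigma$ and to $e\times[0,1]$ we assign the set of $v$ for which the images of $O_e$ and $O'_e$ lie in $T^X_v$ and $T^Y_v$.
To a simplex $e$ of $D_0$ we assign $\{v\mid u(e)\subset T^X_v\}$.
These sets $\tau(e)$ are finite and non-empty, they decrease as the cell increases, and $u(e)\subset T^X_{\tau(e)}$.

Since the charts are matched, $T^Y_{\tau(e)}$ is non-empty.
By (C3) we can extend $u'$ over the skeleta of $D$ so that $u'(e)\subset T^Y_{\tau(e)}$.
After increasing $\Lambda$, the disc $u$ is $\Lambda$-Lipschitz and the disc $u'$ is $\Lambda H$-Lipschitz.

\emph{Step 3: cutting the discs into plates.}
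Refine the cell structure of $D$ to a triangulation of mesh at most $1/\Lambda$.
It has boundedly many simplices.
All plates on $\Sigma$ lie in a finite-dimensional coordinate subspace $V\subset\rr^\infty$.
Extend $a$ and $a'$ to maps $D\to V$ that are affine on the new simplices.
Place $\rr^k$ in further coordinates, and write points of $V\times\rr^k$ as $(z,x)$.

To a simplex $e$ we assign the two plates
\begin{gather*}
\bigl(\{(a(x),x)\mid x\in e\},\ \Lambda|x|,\ u(x)\bigr),\\
\bigl(\{(a'(x),x)\mid x\in e\},\ \Lambda H|x|,\ u'(x)\bigr).
\end{gather*}
Their sizes are at most $1$ and $H$, and they have a common index by Step 2.
So they form a labelling of $D$.
On the boundary, both this labelling and $(O_e,O'_e)$ are less than or equal to the labelling by the plates
\[
\bigl(\Pi_e\times D,\ \nu_e(z),\ \sigma_e(z)\bigr),\qquad
\bigl(\Pi'_e\times D,\ \nu'_e(z),\ \sigma'_e(z)\bigr),
\]
which have the same sizes and images as $O_e$ and $O'_e$.
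Adding two collars gives the required labelling.

Every $q$ that occurs is mapped into $u(D)$ or into one of the original sets $\sigma_e(q_e)$.
So if the sphere has $f_W$-diameter $s$, then by (C2) the disc has $f_W$-diameter at most $C(s+\ep_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frame}]
Lemmas \ref{lem:F3}, \ref{lem:F1} and \ref{lem:ext}(3) give (F3) and (F1), except that the complexes are not yet countable.
In both proofs the triangulations can be taken from a fixed countable list, and a labelled sphere is filled using finitely many further plates and polytopes.

Start with countably many pairs of one-point plates that give $C\ep_0$-dense images in both spaces.
Close off under these constructions, for $X$ and for $Y$, countably many times.
With each plate, include a one-point polytope in it.
Using only the resulting elements of $\mathcal B$ and polytopes, we obtain countable complexes with all the stated properties.
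\end{proof}

\section{Uniqueness of the Standard Gauge}\label{sec:unique}
\begin{prop}\label{prop:unique}
The spaces $X$ and $Y$ are quasi-symmetrically equivalent, with a distortion function of power type.
\end{prop}
\begin{proof}
\emph{Step 1: iteration.}
We choose the constants in the following order:
\begin{itemize}
\item $\omega$ by Proposition \ref{prop:frame};
\item $\Phi$ and $\Gamma$ by Proposition \ref{prop:chart};
\item $\Omega$ by Proposition \ref{prop:frame};
\item $H=H_1$ and $\delta'$ by Proposition \ref{prop:chart}.
\end{itemize}
For the constant scale functions $\di X/\ep_0$ and $\di Y/\ep_0$, one-point spaces are matched charts.
Applying the two propositions alternately, we obtain scale functions $\rho_k$ on $X$ and $\sigma_k$ on $Y$, together with matched charts that all have the same data.
We have
\begin{equation}\label{eq:ratio}
\delta'\le\rho_{k+1}/\rho_k\le1/4,\qquad\delta'\le\sigma_{k+1}/\sigma_k\le1/4.
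\end{equation}

Let $A^k_v\subset X$ and $B^k_v\subset Y$ be the images of the members of the $k$-th covers.
Below, $\Lambda$ is independent of $k$.
By (C3) for $0$-spheres and (C1), these sets have diameter at most $\Lambda$ for $d_{\rho_k}$ and $d_{\sigma_k}$, respectively.

If $A^k_v$ and $A^k_w$ are within $C\ep_0$ of each other, then (C2) joins $T^X_v$ to $T^X_w$ by a path of bounded length.
By (C1), the indices $v$ and $w$ are at bounded distance in the common nerve.
Therefore
\begin{equation}\label{eq:near}
d_{\rho_k}(A^k_v,A^k_w)\le C\ep_0\quad\Longrightarrow\quad\di_{\sigma_k}(B^k_v\cup B^k_w)\le\Lambda .
\end{equation}

\emph{Step 2: the homeomorphism.}
For $x\in X$, choose $v$ with $d_{\rho_k}(x,A^k_v)\le\ep_0$, and choose $h_k(x)\in B^k_v$.
By the last assertions of Propositions \ref{prop:chart} and \ref{prop:frame}, each pair $A^{k+1}_\beta,B^{k+1}_\beta$ lies in the $C\ep_0$-neighborhoods of some pair $A^k_w,B^k_w$.
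So \eqref{eq:near} gives $d_{\sigma_k}(h_kx,h_{k+1}x)\le\Lambda$.
For $l\ge k$, \eqref{eq:ratio} then gives
\[
d_{\sigma_k}(h_lx,h_{l+1}x)\le e^\Lambda4^{k-l}.
\]
Hence $h_l(x)$ converges to a point $h(x)$, and $d_{\sigma_k}(h_kx,hx)$ is bounded.
Using \eqref{eq:near} again and increasing $\Lambda$, we obtain
\begin{equation}\label{eq:ball}
d(x,x')\le\rho_k(x)/\Lambda\quad\Longrightarrow\quad d(hx,hx')\le\Lambda\sigma_k(hx).
\end{equation}

In the same way we get $\bar h:Y\to X$ with the symmetric property.
Both maps are continuous.
If $h_k(x)\in B^k_v$ as above, then $\bar h(h_kx)$ is at bounded $d_{\rho_k}$-distance from $A^k_v$, and hence from $x$.
Letting $k\to\infty$ gives $\bar hh=\id$.
Likewise $h\bar h=\id$.

\emph{Step 3: distortion.}
Fix $x$, and put $a_k=\rho_k(x)$ and $b_k=\sigma_k(hx)$.
For $x'\ne x$, let $k$ be the largest index with $d(x,x')\le a_k$.
By \eqref{eq:ratio}, the distance $d(x,x')$ is comparable to $a_k$.

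Fix $m$ with $4^{m-1}\ge\Lambda$.
If $k\ge m$, then \eqref{eq:ball} gives $d(hx,hx')\le\Lambda b_{k-m}$; otherwise $d(hx,hx')\le b_0$.
The analogue of \eqref{eq:ball} for $\bar h$ gives $d(hx,hx')>b_{k+m}/\Lambda$.
So $d(hx,hx')$ is comparable to $b_k$.
By \eqref{eq:ratio}, every ratio $b_k/b_l$ lies between two fixed positive powers of $a_k/a_l$.
This proves the proposition.
\end{proof}

\section{The Standard N\"obeling Space}\label{sec:model}
\subsection{Construction}
Now let $n\ge0$.
Let $M_0$ be a point.
The vertices of $M_{k+1}$ are the pairs $(v,i)$, where $v$ is a vertex of the barycentric subdivision of $M_k$ and $i\in\nn$.
A set of at most $n+1$ vertices spans a simplex if their first coordinates do.
Forgetting $i$ gives a map $p:M_{k+1}\to M_k$.
Fixing $i$ gives uniformly Lipschitz sections $s_i$ of $p$, with pairwise disjoint images.

Put $\theta=(n+1)/(n+2)$.
Let $\NN^n$ be the inverse limit of the $M_k$, with the metric
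\[
d(x,y)=\sup_k\theta^k\|x_k-y_k\|_1 .
\]
By \cite{BN2} and the characterization theorem \cite{A,L,N}, it is homeomorphic to $\nu^n$.
The map $p$ is $\theta$-Lipschitz on each simplex.
Hence the preimage in $\NN^n$ of a simplex of $M_k$ has diameter at most $2\theta^k$.
Iterating $s_1$ gives sections $e_k:M_k\to\NN^n$, which are equicontinuous for the metrics $d/\theta^k$.

\begin{prop}\label{prop:model}
The space $\NN^n$ is $n$-standard.
\end{prop}
\begin{proof}
It is complete, separable and bounded.
The preimages of the open stars of $M_k$ form a cover with multiplicity at most $n+1$, mesh at most $4\theta^k$, and Lebesgue number at least $\theta^k/(n+2)$.
So the Nagata dimension is at most $n$.

Given a pair $(u,r)$, write $u_k$ for the $k$-th coordinate of $u$.
For $\ep\le1$, take the least $k$ with $2\theta^k\le\ep r$.
The maps $e_{k+1}s_iu_k$ are $\ep r$-close to $u$, and their images are at least $2\theta^{k+1}$ apart.
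This construction preserves normality, so $\NN^n$ is uniformly $n$-branching.

Finally, let $u$ be a sphere with $\di u\le r$.
Choose $l$ with $\theta^l$ comparable to $r$ such that $u_l$ lies in an open star.
Then $u_l$ contracts in that star.

For $k\ge l$, let $v$ be a simplicial approximation of $u_{k+1}$.
The simplicial maps $v$ and $s_1pv$ have the same projection to $M_k$.
So they are joined by a simplicial map of the standard triangulation of the prism, whose dimension is at most $n$.
Together with straight-line homotopies, this joins $e_{k+1}u_{k+1}$ to $e_ku_k$.
The tracks have diameter at most a constant times $\theta^k$.
For the metric $d/r$, the modulus depends only on that of $u$ and on $k-l$.
Concatenating these homotopies gives the required discs.
\end{proof}

\subsection{Proofs of the Theorems}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be $n$-standard.
For $n\ge1$, it is equivalent to $\NN^n$ by Propositions \ref{prop:unique} and \ref{prop:model}.

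For $n=0$, the space $X$ is uniformly disconnected, so after a bi-Lipschitz change it is ultrametric \cite{DS}.
If $a>0$ is small enough, then each closed ball of radius $a^k\di X$ splits into countably infinitely many closed balls of radius $a^{k+1}\di X$.
By completeness, $X$ is bi-Lipschitz equivalent to $\nn^\nn$ with the metric $a^{\min\{k\mid x_k\ne y_k\}}$.
These metrics are powers of one another, and the same argument applies to $\NN^0$.

Conversely, let $h:\NN^n\to X$ be quasi-symmetric.
Completeness, separability, boundedness and uniform perfectness are quasi-symmetric invariants \cite{H,TV}.
So is the Nagata dimension \cite[Theorem 1.2]{LS}.
Since $\NN^n$ is uniformly perfect, for $x\in\NN^n$ and $0<r'\le\di X$ there is $z$ with $d(hx,hz)$ comparable to $r'$.
Put $r=d(x,z)$.

Divide the two metrics by $r$ and $r'$.
For each $R$, the maps $h$ and $h^{-1}$ are then bounded and uniformly continuous on the balls of radius $R$ about $x$ and $hx$, with bounds independent of $x$ and $r'$.
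Thus $h$ and $h^{-1}$ carry normal families to normal families, and they preserve upper and lower bounds on relative distances up to a change of constants.
So $X$ is uniformly $(n-1)$-connected and uniformly $n$-branching.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Necessity follows from the invariance of the Nagata dimension.
For sufficiency, by Theorem \ref{thm:main} it is enough to embed the given space $Z$ into $\NN^n$.
We may assume that $\di Z\le1$.

Fix $a>0$.
Take countable open covers $\mathcal U_k$ with multiplicity at most $n+1$, mesh at most $a^k$, and Lebesgue number at least $a^k/c_1$, where $\mathcal U_0=\{Z\}$ and $c_1$ is independent of $a$.
Let $P_k$ be the nerves.
Partitions of unity give maps $\pi_k:Z\to P_k$ whose Lipschitz constants are at most a constant times $a^{-k}$.
If $a$ is small enough, then $\pi_k$ sends each member of $\mathcal U_{k+1}$ into an open star of the barycentric subdivision of $P_k$.
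This defines a simplicial map from $P_{k+1}$ to that subdivision.
Giving distinct labels $i$ to distinct vertices, we realize $P_k$ inductively as a subcomplex of $M_k$, so that these maps are restrictions of $p$.

Let $\Delta_k(z)$ be the simplex spanned by the members of $\mathcal U_k$ that contain $z$.
Then $p(\Delta_{k+1}(z))\subset\Delta_k(z)$, so these simplices determine a point $g(z)\in\NN^n$.
If $d(z,z')<a^k/c_1$, then $\Delta_k(z)$ meets $\Delta_k(z')$, and $d(gz,gz')\le4\theta^k$.
If $d(z,z')>a^k$, then the two simplices are disjoint, and $d(gz,gz')\ge2\theta^k$.
Hence $d(gz,gz')$ is comparable to a fixed power of $d(z,z')$, and $g$ is a quasi-symmetric embedding.
\end{proof}

\end{document}
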